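\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\blacksquare$}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\Large\bf Explicit Highly Entangled Subspaces and\\[3pt]
Short-Seed Decoupling from the Clifford Group}\\[2\baselineskip]
{\bf ABSTRACT}
\end{center}

Hyperbolic subspaces of the orthogonal space $\Omega^+(2n,2)$ are used to construct an explicit subspace of $\CC^d\otimes\CC^d$, of dimension $d^{2-o(1)}$, in which every unit vector has entanglement at least $\log d-19$. Such subspaces were known to exist by a random choice. The construction rests on a family of Clifford matrices, indexed by $O(\log^3 n)$ bits, that decouples $n$ qubits from an arbitrary reference system at the optimal rate. It also gives explicit almost Euclidean sections of the trace norm.

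\section{Introduction}

The problem is to write down a large linear space of $d\times d$ matrices in which every matrix has its singular values spread almost evenly. A unit vector of $\CC^d\otimes\CC^d$ is a matrix $M$ with Frobenius norm $\|M\|_2=1$. Its {\em entanglement} is $S(MM^*)\le\log d$, where $S(\rho)=-\tr\rho\log\rho$ and logarithms are to base 2.

Hayden, Leung and Winter \cite{HLW} showed that in a random subspace of dimension about $d^2/(\log d)^{5/2}$ every unit vector has entanglement $\log d-O(1)$. Similarly the trace norm $\|M\|_1$ is almost Euclidean on random subspaces of dimension proportional to $d^2$ \cite{FLM}. Explicit constructions have lagged far behind. The randomizing maps of \cite{AS}, \cite{DN} give entanglement $\log d-O(1)$ in dimension of order $d$. The subspaces of \cite{GHP}, \cite{BC} can be much larger, but their entanglement is then much smaller. We know of no earlier explicit subspace with entanglement $(1-o(1))\log d$ and dimension $d^{1+c}$, for any fixed $c>0$.

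Theorem~2 reaches entanglement $\log d-19$ in dimension $d^2/2^{O((\log\log d)^3)}$. It is the analogue for matrices of Indyk's embedding of $\ell_2$ in $\ell_1$ \cite{Indyk} (see also \cite{FHS}). Theorem~3 derives explicit mixed states that are almost maximally entangled and yet almost uncorrelated. Both follow from Theorem~1, which concerns decoupling. Table~I compares the parameters with earlier ones.

A {\em state} is a positive semidefinite matrix of trace 1. Let $\rho$ be a state on $\CC^{2^n}\otimes R$, where the first factor consists of $n$ qubits and the {\em reference system} $R$ has any finite dimension. Write $\rho_R$ for its marginal on $R$. We say that $\rho$ has {\em min-entropy at least $k$} if
\begin{equation}\label{eq:min}
\rho\le 2^{-k}\,I\otimes\sigma\quad\mbox{for some state $\sigma$ on $R$.}
\end{equation}
Here $-n\le k\le n$. For a unitary matrix $U$ on the qubits, $\rho^U$ denotes the state obtained by applying $U$ and discarding all but the first $m$ qubits. A family $U_s$, $s\in\{0,1\}^b$, is {\em decoupling}, with {\em seed length} $b$ and error $\eps$, if
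\begin{equation}\label{eq:dec}
\EE_s\,\big\|\rho^{U_s}-2^{-m}I\otimes\rho_R\big\|_1\le\eps
\end{equation}
for every $R$ and every $\rho$ satisfying (\ref{eq:min}).

A unitary 2-design is decoupling for $m\le (n+k)/2-\log(1/\eps)$ \cite{DBWR}, but its seed length is at least proportional to $n$. The question of shorter seeds was raised in \cite{BFW}, \cite{BFSS}. In \cite{BFSS} it is shown that spectral arguments require long seeds, and that non-explicit families with short seeds exist when there is no reference system. Theorem~1 allows any reference system, has seed length $O(\log n\,\log^2(n/\eps))$, and gives up only eight qubits compared with a 2-design.

The algebraic framework follows Calderbank, Hardin, Rains, Shor and Sloane \cite{CHRSS}. They obtained Grassmannian packings from totally singular subspaces of a binary orthogonal space, by writing each projection as a signed average over a subgroup of an extraspecial group. We apply similar averages to states, and choose the binary subspace pseudorandomly. The way in which seed bits are reused is that of Nisan and Wigderson \cite{NW} and Trevisan \cite{Tre}, in the form given in \cite{RRV}. It was shown in \cite{DPVR} to extract classical bits in the presence of a quantum reference system. The new steps are to run this argument on cosets in the orthogonal space, and to correct the resulting vectors so that they span a hyperbolic subspace, that is, a set of qubits.

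\section{The algebraic framework}

We follow the notation of \cite{CHRSS}; see also \cite{CCKS}. Index the coordinate vectors $|u\rangle$ of $\CC^{2^n}$ by $u\in\FF_2^n$, and put
\[
X(a)|u\rangle=|u+a\rangle,\qquad Y(b)|u\rangle=(-1)^{b\cdot u}|u\rangle .
\]
These real matrices generate an extraspecial group $E$. We identify $\bar E=E/\{\pm I\}$ with $\FF_2^{2n}$, and for $v=(a,b)$ write $g_v=X(a)Y(b)$. The space $\bar E$ carries the quadratic form $Q(a,b)=a\cdot b$, of type $\Omega^+(2n,2)$. Its bilinear form $B$ records commutation:
\begin{equation}\label{eq:comm}
g_vg_ug_v^t=(-1)^{B(u,v)}g_u .
\end{equation}
Orthogonal complements in $\bar E$ are taken with respect to $B$.

Vectors $e_1,f_1,\dots,e_m,f_m$ form {\em hyperbolic pairs} if
\[
Q\Big(\sum_i\alpha_ie_i+\beta_if_i\Big)=\sum_i\alpha_i\beta_i .
\]
Their span $H$ is a {\em hyperbolic subspace}, the sum of the two totally singular subspaces $\langle e_i\rangle$ and $\langle f_i\rangle$. By Witt's theorem the list extends to $n$ pairs. An extension can be found in polynomial time by splitting off one pair after another, since every 3-dimensional subspace contains a nonzero singular vector.

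The normalizer $L$ of $E$ in the real orthogonal group is the Clifford group, and it induces $O^+(2n,2)$ on $\bar E$ (\cite{CCKS}, Lemma~2.14). So some $U\in L$ carries $e_i,f_i$ to the generators $X$, $Y$ of the $i$th qubit, for $1\le i\le m$. A circuit of $O(n^2)$ gates for $U$, up to a scalar, can be computed in polynomial time \cite{AG}.

Every matrix $\rho$ on $\CC^{2^n}\otimes R$ has a unique expansion $\rho=\sum_{u\in\bar E}g_u\otimes r_u$. For $C\subseteq\bar E$ put
\[
\rho_C=\sum_{u\in C}g_u\otimes r_u .
\]
In particular $\rho_0=2^{-n}I\otimes\rho_R$. For a subspace $W$ and a vector $w$, equation (\ref{eq:comm}) gives
\begin{equation}\label{eq:avg}
\rho_{w+W}=\frac1{|W^\perp|}\sum_{v\in W^\perp}(-1)^{B(w,v)}\,g_v\rho g_v^t ,
\end{equation}
where $g_v$ acts as the identity on $R$. Thus $\rho_W$ is a state whenever $\rho$ is. Also the map $\rho\mapsto\rho_{w+W}$ does not increase the trace norm. Applying it to $\rho_{C'}$, we see that
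\begin{equation}\label{eq:mono}
\|\rho_C\|_1\le\|\rho_{C'}\|_1\quad\mbox{if $C$ is a coset of a subspace and $C\subseteq C'$.}
\end{equation}

Now let $\rho$ be a state, $w\notin W$ and $W'=W+\langle w\rangle$. Then $\rho_{W'}=\rho_W+\rho_{w+W}$. Conjugating by $g_v$, where $v\in W^\perp$ and $B(w,v)=1$, turns this state into $\rho_W-\rho_{w+W}$. Any two states $\rho_+,\rho_-$ satisfy \cite{BH}
\[
S\Big(\frac{\rho_++\rho_-}2\Big)-\frac{S(\rho_+)+S(\rho_-)}2\le\frac12\|\rho_+-\rho_-\|_1 .
\]
Hence
\begin{equation}\label{eq:step}
\|\rho_{W'}-\rho_W\|_1=\|\rho_{w+W}\|_1,\qquad
S(\rho_W)-S(\rho_{W'})\le\|\rho_{w+W}\|_1 .
\end{equation}

Finally, with $H$ and $U$ as above, $U\rho_HU^t$ is the tensor product of $\rho^U$ and the maximally mixed state on the last $n-m$ qubits, while $\rho_0$ is fixed by $U$. Therefore
\begin{equation}\label{eq:out}
\begin{aligned}
\|\rho^U-2^{-m}I\otimes\rho_R\|_1&=\|\rho_H-\rho_0\|_1,\\
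m+S(\rho_R)-S(\rho^U)&=S(\rho_0)-S(\rho_H).
\end{aligned}
\end{equation}
The task is thus to build $H$ one vector at a time, in such a way that each new coset carries little of $\rho$.

\section{Pseudorandom cosets}

We use the small-bias vectors of \cite{AGHP}. Fix $h$, put $t=2h$, and read a string of $t$ bits as a pair $(\alpha,\beta)$ of elements of $\FF_{2^h}$. Let $x=x(\alpha,\beta)\in\bar E$ be the vector defined by
\[
B(x,v)=\operatorname{Tr}\Big(\beta\sum_{i=0}^{2n-1}v_i\alpha^i\Big)\quad\mbox{for all $v\in\bar E$,}
\]
where $\operatorname{Tr}$ is the trace to $\FF_2$. If $v\ne0$ the polynomial in $\alpha$ has fewer than $2n$ roots. So for a uniformly random string
\begin{equation}\label{eq:bias}
0\le\EE\,(-1)^{B(x,v)}\le\delta:=2n/2^h\qquad(v\neq0).
\end{equation}

The following lemma is a version for cosets of estimates in \cite{AS}, \cite{FS}.

\paragraph{Lemma 1.}
{\em If the state $\rho$ has min-entropy at least $k$ and $W$ is any subspace of $\bar E$, then}
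\[
\EE_x\|\rho_{x+W}\|_1\le 2^{(\dim W+1-n-k)/2}+\sqrt{2\delta}.
\]

\paragraph{Proof.}
For $v\in W^\perp$ let $\tau_v=g_v\rho g_v^t/|W^\perp|$, so that $\sum_v\tau_v=\rho_W$. By (\ref{eq:min}), $\tau_v\le\lambda\omega$, where $\lambda=2^{\dim W-n-k}$ and $\omega$ is the state $2^{-n}I\otimes\sigma$. Put $\theta=(\omega+\rho_W)/2$. Then
\[
\tau_v\le2\lambda\theta,\qquad\rho_W\le2\theta .
\]
We work on the support of $\theta$. Since $\tr\theta=1$, H\"older's inequality with exponents $4,2,4$ gives $\|Z\|_1\le\|\theta^{-1/4}Z\theta^{-1/4}\|_2$ for every $Z$. Take $Z=\rho_{x+W}$ and use (\ref{eq:avg}):
\[
\|\rho_{x+W}\|_1^2\le\sum_{v,v'}(-1)^{B(x,v+v')}a_{vv'},\qquad
a_{vv'}=\tr\big(\theta^{-1/2}\tau_v\theta^{-1/2}\tau_{v'}\big)\ge0 .
\]
The two bounds involving $\theta$ show that $\sum_va_{vv}\le2\lambda$ and $\sum_{v,v'}a_{vv'}\le2$. By (\ref{eq:bias}) the mean of $\|\rho_{x+W}\|_1^2$ is at most $2\lambda+2\delta$. Now take square roots. \qed

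\medskip
Using $t$ new bits for every vector would be too expensive. The bits are shared by means of the weak designs of \cite{RRV}, whose short construction we recall.

\paragraph{Lemma 2.}
{\em For any $N$ one can find, in time polynomial in $N$ and $t$, subsets $T_1,\dots,T_N$ of a set of size $t^2$ such that $|T_i|=t$ and}\[
\sum_{l<i}2^{|T_i\cap T_l|}\le3(i-1)\qquad(1\le i\le N).
\]

\paragraph{Proof.}
Each $T_i$ will contain one point from each row of a $t\times t$ array. Suppose $T_1,\dots,T_{i-1}$ are given. If these points are chosen independently and uniformly, the sum has mean $(i-1)(1+1/t)^t\le3(i-1)$. Choose them one at a time so that the conditional mean does not increase. \qed

\section{The construction from hyperbolic subspaces}

\paragraph{Theorem 1.}
{\em Let $|k|\le n$, $0<\eps<1$ and}
\[
1\le m\le\frac{n+k}2-\log\frac1\eps-8 .
\]
{\em There is a family $U_s\in L$, $s\in\{0,1\}^b$, with}
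\[
b\le4h^2(1+10\ln n),\qquad h=\lceil\log(144n^3/\eps^2)\rceil,
\]
{\em such that every state $\rho$ of min-entropy at least $k$, with any reference system, satisfies (\ref{eq:dec}) and}
\begin{equation}\label{eq:ent}
\EE_s\,S(\rho^{U_s})\ge m+S(\rho_R)-\eps .
\end{equation}
{\em A circuit for $U_s$ can be computed from $s$ in time polynomial in $n$ and $1/\eps$.}

\paragraph{Proof.}
With this value of $h$ we have $\sqrt{2\delta}\le\eps/(6n)$. We build a hyperbolic subspace $H$ in rounds, starting from $H=0$.

Suppose that at the start of a round $H$ is spanned by $m-j$ hyperbolic pairs, where $j\ge1$. The round will add $r=\lceil j/10\rceil$ pairs. Note that $r\le j$, $2r\le j+1$ and $10r\le j+9$. Since $m\le n-8$, we can extend the pairs of $H$ by $2r$ further pairs $e_1,f_1,\dots,e_{2r},f_{2r}$. Let $F$ be the span of these further pairs. It depends only on the earlier rounds, and
\[
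\bar E=H\oplus F\oplus(H+F)^\perp .
\]

Read $t^2$ new bits of the seed, and take $T_1,\dots,T_{2r}$ from Lemma~2. Let $x_i$ be the small-bias vector defined by the bits in $T_i$, and let $x_i'$ be its component in $(H+F)^\perp$. Define $c_{il}\in\FF_2$, for $1\le i\le l\le2r$, by the identity of quadratic forms
\[
\sum_{i\le l}c_{il}a_ia_l=Q\Big(\sum_ia_ix_i'\Big)+a_1a_2+a_3a_4+\dots+a_{2r-1}a_{2r},
\]
and set
\[
w_i=x_i'+e_i+\sum_{l\ge i}c_{il}f_l .
\]
These vectors lie in $H^\perp$, and
\[
Q\Big(\sum_ia_iw_i\Big)=Q\Big(\sum_ia_ix_i'\Big)+\sum_{i\le l}c_{il}a_ia_l
=a_1a_2+\dots+a_{2r-1}a_{2r}.
\]
So $w_1,\dots,w_{2r}$ are $r$ new hyperbolic pairs, and we adjoin them to $H$ at the end of the round. The correction has changed each vector only within $H+F$:
\begin{equation}\label{eq:cong}
w_i\equiv x_i\pmod{H+F}.
\end{equation}

Each round replaces $j$ by at most $0.9j$. So after at most $1+10\ln n$ rounds $H$ has $m$ pairs, and we let $U_s$ be a corresponding element of $L$. Each round uses $t^2=4h^2$ bits. This proves the statements about seed length and running time.

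We now estimate the effect of one vector. In the round above put $W_{i-1}=H+\langle w_1,\dots,w_{i-1}\rangle$. Fix $i$, the bits of the earlier rounds, and the bits of the present round outside $T_i$. As the bits in $T_i$ vary, $x_l$ takes at most $2^{|T_i\cap T_l|}$ values. Let $W^*$ be spanned by $H$, $F$ and all the values taken by $x_1,\dots,x_{i-1}$. Then $W^*$ does not depend on the bits in $T_i$, and by Lemma~2
\[
\dim W^*\le2(m-j)+4r+6r\le2m-j+9 .
\]
By (\ref{eq:cong}), $w_i+W_{i-1}\subseteq x_i+W^*$ for every value of these bits. We may therefore apply (\ref{eq:mono}) and then Lemma~1. Since $n+k\ge2m+2\log(1/\eps)+16$, we obtain
\begin{equation}\label{eq:one}
\EE\,\|\rho_{w_i+W_{i-1}}\|_1\le\EE\,\|\rho_{x_i+W^*}\|_1
\le\frac\eps8\,2^{-j/2}+\frac\eps{6n}.
\end{equation}
The same bound then holds for the mean over the whole seed.

The round contains $2r$ vectors, and $r2^{-j/2}\le\sum_{j-r<j'\le j}2^{-j'/2}$. The ranges of $j'$ for different rounds are disjoint. So the sum of (\ref{eq:one}) over all $2m$ vectors is at most
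\[
\frac\eps4\sum_{j'\ge1}2^{-j'/2}+\frac{2m\eps}{6n}
\le\Big(\frac{1+\sqrt2}4+\frac13\Big)\eps<\eps .
\]
By (\ref{eq:step}), this sum bounds the means of both $\|\rho_H-\rho_0\|_1$ and $S(\rho_0)-S(\rho_H)$ for the final $H$. Now (\ref{eq:dec}) and (\ref{eq:ent}) follow from (\ref{eq:out}). \qed

\paragraph{Remarks.}
(a) For no family can $m$ exceed $(n+k+1)/2$, when $k$ is an integer. If $k\ge0$, take $R$ trivial and $\rho$ maximally mixed on a subspace of dimension $2^k$. If $k<0$, take $\rho$ pure with $2^{-k}$ equal Schmidt coefficients. In either case the rank of $\rho^U$ is at most $2^{n+k-2m}$ times that of $2^{-m}I\otimes\rho_R$, whose nonzero eigenvalues are all equal. If this ratio is at most $1/2$, the trace norm in (\ref{eq:dec}) is at least 1.

(b) Within the Clifford group the seed length must grow with $n-k$. The first output qubits of $N$ elements of $L$ span a subspace of $\bar E$ of dimension at most $2N$. This lies in a nondegenerate subspace corresponding to at most $2N$ qubits. Entangle those qubits maximally with $R$ and make the others maximally mixed. The min-entropy is at least $n-4N$, and none of the $N$ elements decouples the state. Hence $b>\log(n-k)-2$.

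\section{Highly entangled subspaces}

When there is no reference system, every state satisfies (\ref{eq:min}) with $k=0$. The seed is now short enough to be stored in the matrix itself.

\paragraph{Theorem 2.}
{\em Let $0<\eps<1$, $c=16+2\lceil\log(1/\eps)\rceil$, $d=2^q$ with $q>c$, and $d'=d/2^c$. There is an explicit space $\mathcal S$ of complex $d'\times d$ matrices, having a basis of real matrices, with}
\[
\dim\mathcal S\ge d^2\,2^{-O(\log q\,\log^2(q/\eps))},
\]
{\em such that every $M\in\mathcal S$ with $\|M\|_2=1$ satisfies}
\[
\Big\|MM^*-\frac I{d'}\Big\|_1\le\eps,\qquad
S(MM^*)\ge\log d'-\eps,\qquad
1-\frac\eps2\le\frac{\|M\|_1}{\sqrt{d'}}\le1 .
\]
{\em The space is the image of an isometry whose circuit can be computed in time polynomial in $q$ and $1/\eps$. In particular, $\CC^d\otimes\CC^d$ has an explicit subspace of dimension $d^2/2^{O((\log\log d)^3)}$ in which every unit vector has entanglement at least $\log d-19$.}

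\paragraph{Proof.}
Let $b$ be the integer part of the bound in Theorem~1, evaluated at $n=2q$. We show that $\dim\mathcal S\ge d^2/4^{b+c}$. If $q\le b+c$, the multiples of the matrix $(I\ \,0)$ suffice. Otherwise put
\[
m=q-b-c,\qquad n=2m+c\le2q .
\]
Theorem~1 applies with $k=0$, and we pad its seed to exactly $b$ bits.

For $\psi\in\CC^{2^n}$, arrange the entries of $U_s\psi$ as a $2^m\times2^{m+c}$ matrix $M_s(\psi)$, with rows indexed by the first $m$ qubits. Form the block diagonal matrix
\[
J\psi=2^{-b/2}\bigoplus_{s\in\{0,1\}^b}M_s(\psi),
\]
which has size $d'\times d$. The map $J$ is a linear isometry with real coefficients. Its image $\mathcal S$ has dimension $2^n=d^2/2^{2b+c}$. To implement $J$, prepare the uniform superposition of the seeds, copy the seed, and apply $U_s$ controlled on it.

Let $\psi$ be a unit vector, $\rho=\psi\psi^*$ and $M=J\psi$. Then $M_s(\psi)M_s(\psi)^*=\rho^{U_s}$, so
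\[
\Big\|MM^*-\frac I{d'}\Big\|_1=\EE_s\|\rho^{U_s}-2^{-m}I\|_1,\qquad
S(MM^*)=b+\EE_sS(\rho^{U_s}).
\]
The first two assertions follow from (\ref{eq:dec}) and (\ref{eq:ent}). If $p_1,\dots,p_{d'}$ are the eigenvalues of $MM^*$, then
\[
1\ge\frac{\|M\|_1}{\sqrt{d'}}=\sum_i\sqrt{p_i/d'}\ge\sum_i\min(p_i,1/d')\ge1-\frac\eps2 ,
\]
which is the third. For the last statement take $\eps=1/2$, so that $c=18$, and append zero rows. \qed

\paragraph{Examples.}
(a) The real matrices in $\mathcal S$ form a subspace of dimension $d^{2-o(1)}$ on which the trace norm is Euclidean to within a factor $(1-\eps/2)^{-1}$. This holds for fixed $\eps$, and also for $\eps=1/\log d$.

(b) The isometry $J$ gives an explicit code for the superdense coding of quantum states, which was introduced with random unitaries in \cite{HHL}. By polar decomposition, $J\psi$ has inner product at least $1-\eps/2$ with a maximally entangled vector of $\CC^{d'}\otimes\CC^d$. A sender who knows $\psi$ and shares $\log d'$ entangled pairs with the receiver can create that vector by sending $\log d$ qubits. The receiver then inverts $J$. For fixed $\eps$ this conveys a state of $2\log d-O((\log\log d)^3)$ qubits, with no shared randomness and with a decoding circuit of size polynomial in $\log d$.

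\medskip
The {\em entanglement of formation} of a state on $\CC^d\otimes\CC^d$ is the least average entanglement among its decompositions into pure states. Its {\em mutual information} is the sum of the entropies of its two marginals minus its own entropy. It was shown in \cite{HLW} that for random states the first can be nearly maximal while the second is very small.

\paragraph{Theorem 3.}
{\em For $d=2^q$, $q>18$, there is an explicit state on $\CC^d\otimes\CC^d$ whose entanglement of formation is at least $\log d-19$, and whose mutual information and distillable entanglement are $O((\log\log d)^3)$.}

\paragraph{Proof.}
Take the normalized projection onto the subspace in the last statement of Theorem~2. Every pure state in a decomposition of it lies in that subspace, and so has entanglement at least $\log d-19$. The mutual information is at most $2\log d-\log\dim\mathcal S$. The distillable entanglement of any state is at most half its mutual information \cite{CW}. \qed

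\section{A table}

The upper part of Table~I lists subspaces of $\CC^d\otimes\CC^d$ with entanglement $\log d-O(1)$. The lower part lists families satisfying (\ref{eq:dec}) for fixed $\eps$.

\begin{center}
{\em Table I.} Comparison of parameters\\[6pt]
\begin{tabular}{lll}
dimension & type & source\\ \hline
$\Omega(d^2/(\log d)^{5/2})$ & random & \cite{HLW}\\
$\Omega(d)$ & explicit & \cite{AS}, \cite{DN}\\
$d^2/2^{O((\log\log d)^3)}$ & explicit & Theorem 2\\[10pt]
seed length & type & source\\ \hline
$\Theta(n)$ & explicit, any $R$ & 2-designs, \cite{DBWR}\\
$O(1)$ & random, trivial $R$ only & \cite{BFSS}\\
$O(\log^3n)$ & explicit, any $R$ & Theorem 1
\end{tabular}
\end{center}

The exponent 2 in Theorem~2 is best possible, but the factor $2^{O((\log\log d)^3)}$ is larger than for random subspaces, and we do not know how to remove it. The theorem gives no comparable bound on the largest singular value. Our constants are also large, so the construction is of interest only asymptotically.

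\end{document}
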